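\documentclass[12pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\jv}{\mathbf{j}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\bb}{\mathrm{b}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{#1}:\ }
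\newcommand{\pf}{\smallskip\textit{Proof.}\ }
\newcommand{\QED}{\hfill QED\medskip}

\begin{document}

\title{MANY-BODY SCATTERING AND\\ ASYMPTOTIC COMPLETENESS IN\\
RELATIVISTIC LORENTZ ELECTRODYNAMICS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The complete equations of covariant massive Lorentz electrodynamics (LED) are studied for any number $N$ of spinning particles, with unconstrained world-lines and no symmetry. The bare parameters satisfy a linear stability condition, which does not force the coupling to be weak. It is proven that distant like charges with arbitrary relativistic velocities, accompanied by weak radiation of finite energy, either come within a fixed distance of each other or scatter: the solution is then global and splits, in energy norm, into $N$ solitons and a free wave. At low energy they always scatter. For localized radiation the logarithmically modified wave operators are constructed, and they are shown to be asymptotically complete at low energy. This yields a Poincar\'e-covariant scattering operator for like charges at low energy and all impact parameters, and for arbitrary charges at all energies and large impact parameters.
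\end{abstract}

\section{Introduction}

Lorentz electrodynamics (LED) treats the electron as a small charged body which moves and spins in the Maxwell field, its own field included; see \cite{spohn}. The truly relativistic version is due to Nodvik \cite{nodvik} and, in a form with positive bare moment of inertia, to Appel and Kiessling \cite{AK1}. They showed that the Lorentz electron leaves any scattering process with the rest mass and spin magnitude with which it entered. In \cite{AK2} they proved that scattering does take place for one particle with a fixed center, given rotation-reflection symmetric data and a small ratio of electrostatic to bare mass. That paper closes by naming many-body scattering as the eventual goal. It also points to an obstacle: every particle brings its own simultaneity, so that the foliation of spacetime has to be found along with the solution.

In this paper we develop the many-body scattering theory of the full relativistic model. For any number of linearly stable particles we prove the following.

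\begin{itemize}
\item Let the particles be far apart, and let each pair either be slow and repulsive or be on course to miss widely. If the radiation has small energy, the Cauchy problem has a unique global solution, which splits in energy norm into solitons and a free wave (Theorem 1). No decay of the radiation is assumed.
\item For like charges and weak radiation, a close encounter is the only obstruction to scattering, whatever the velocities (Theorem 2).
\item Every incoming configuration with distinct velocities and localized radiation is realized by exactly one solution. At low energy the resulting wave operators are complete, with no restriction on impact parameters or deflection angles. At high energy the scattering operator exists for large impact parameters (Theorem 3).
\end{itemize}

\noindent
Our charge densities are smooth, and we treat neither close encounters nor the limit of vanishing bare mass.

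Most earlier rigorous work concerns the semi-relativistic Abraham model. For one particle, long-time asymptotics were obtained in \cite{KS,IKS}, finite energy scattering at small charge in \cite{germain}, and asymptotic stability with translation and spin, in two dimensions, in \cite{kopylova}. For several particles there are global existence \cite{BDD} and effective dynamics over long finite times \cite{KuS}. The closest result known to us is that of Zou \cite{zou}, who constructs a modified scattering map for two spinless \emph{point} charges with retarded interaction and Landau--Lifshitz self-force. There the coupling is small relative to the impact parameter, and the field has no degrees of freedom of its own. For Newtonian particles with long-range forces see \cite{herbst,FKM,rein}.

Our proofs rest on an exact formula for the field of an accelerated spinning particle, as its co-moving soliton field plus free waves which are linear in the accelerations. This turns LED into a system of Volterra equations, and the foliation is read off afterwards. The idea of subtracting the co-moving soliton comes from the Abraham model \cite{IKS,germain}. Slow groups of particles are controlled by a monotone functional of the kind long used for repulsive $N$-body systems \cite{lavine,vaserstein}. The spin conservation argument is that of \cite{AK1,AK2}. The logarithmic modification goes back to Dollard \cite{dollard}, and its relativistic coefficient appears in \cite{SS,zou}.

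\section{Notation}

We use Gaussian units with speed of light $1$, and signature $+2$. In a fixed laboratory frame an event is $x=(t,\xv)$. In any frame a field tensor $F$ is identified with its pair $(E,B)$, and $\La F$ denotes the action of a Lorentz matrix on it. Integrals without a stated measure are over $y\in\R^3$, and $\jb{y}=(1+|y|^2)^{1/2}$. We write $\|F\|$ for the $L^2$ norm of $(E,B)$ on a slice of constant $t$.

A \emph{free field} is a smooth solution of the source-free Maxwell equations on $\R^{1,3}$. It is \emph{localized} if $\|F\|<\infty$ and if, for every $\theta'<1$,
\begin{equation}
|F|+|\partial F|=O(\jb{t}^{-5/2})\qquad\text{on }|\xv|\le\theta'|t|.
\label{loc}
\end{equation}
This class is Poincar\'e invariant and contains all free fields with compactly supported data.

A number $\theta<1$ bounds all laboratory speeds. Thus proper time and laboratory time are comparable, and we use either as the argument of a particle variable. Constants $C$, $c$, $L$ depend only on $\theta$, $N$ and the particle parameters, unless the context is asymptotic.

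\section{Covariant massive LED with $N$ particles}

We state the equations of \cite{AK1} in Fermi--Walker components. The particle index is dropped whenever possible.

\subsection{Kinematics}

A \emph{state} is a triple $\zeta=(z,\La,\om)$. Here $z=(t,q)$ is the center, $\La$ is a proper orthochronous Lorentz matrix whose columns form the Fermi--Walker frame, and $\om\in\R^3$ is the angular velocity in that frame. The four-velocity is $u=\La(1,0)=\gamma(1,v)$. With a dot for $\dd/\dd\tau$, a \emph{motion} obeys
\begin{equation}
\dot z=u,\qquad \dot\La=\La\,\Gamma(a),\qquad \Gamma(a)(s,y)=(a\cdot y,\,sa).
\label{kin}
\end{equation}
We collect the accelerations in $b=(a,\dot\om)\in\R^6$. For a particle of radius $R$ we require that $b$ be continuous, $|a|R<1$ and $|\om|R<1$. At proper time $\tau$ the particle occupies the disc
\[
\cB_\tau=\{X(\tau,y):|y|\le R\},\qquad X(\tau,y)=z(\tau)+\La(\tau)(0,y).
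\]
We have $\partial_\tau X=\nu u$ with $\nu=1+a\cdot y>0$. Hence later discs lie strictly to the future of the hyperplanes of earlier ones, and $(\tau,y)$ are coordinates on the world-tube. The tubes of different particles are required to be disjoint. We put $r_{ij}(t)=|q_i(t)-q_j(t)|$.

\subsection{Field equations}

The charge density $f$ is smooth, radial and supported in $|y|\le R$, with total charge $e\ne0$. Put $\jv=f\,\om\times y$. Nodvik's current equals $\La(f,\jv/\nu)$ at $X(\tau,y)$, and $F$ solves Maxwell's equations with the sum of the $N$ currents as source. On a tube the components $(E,B)=\La^{-1}F(X(\tau,y))$ therefore satisfy
\begin{equation}
\partial_\tau E=\nabla\times(\nu B)-4\pi\jv,\qquad
\partial_\tau B=-\nabla\times(\nu E),\qquad \nabla\cdot B=0 .
\label{fermi}
\end{equation}

\subsection{World-gyrograph and world-line equations}

The bare mass is a radial measure $f_m\ge0$ on $|y|\le R$, with total mass $m_\bb$ and moment of inertia $I_\bb>0$. Put
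\[
M_\bb(\om)=\int\frac{f_m}{\sqrt{1-|\om\times y|^2}},\qquad
s_\bb(\om)=\int\frac{y\times(\om\times y)f_m}{\sqrt{1-|\om\times y|^2}} .
\]
Since $s_\bb$ is the gradient of $-\int(1-|\om\times y|^2)^{1/2}f_m$, its derivative $Ds_\bb$ is positive definite. The equations of motion are
\begin{align}
\dot s_\bb&=\int y\times(\nu fE+\jv\times B),\label{gyro}\\
M_\bb a+\dot P&=\int(\nu fE+\jv\times B),\qquad P=-\int y\,(\jv\cdot E).\label{line}
\end{align}
Equation \eqref{line} is the space part of the law for the Minkowski momentum $\La(M_\bb,P)$, in which $P$ comes from Nodvik's tensor mass. The time part reads $\dot M_\bb+a\cdot P=\int\jv\cdot E$. It follows from \eqref{gyro}, because $\dot M_\bb=\om\cdot\dot s_\bb$. The system is invariant under the Poincar\'e group and under time reversal.

\subsection{Solitons and their spin}

Let $E_0$ and $B_\om$ be the decaying static fields of $f$ and $\jv$. Put $U=\int E_0^2/8\pi$ and $U_\om=\int B_\om^2/8\pi$. The \emph{soliton field} $S_\zeta$ equals $(E_0,B_\om)$ in the inertial frame with origin $z$ and axes $\La$. The renormalized mass is $m=M_\bb+U+U_\om$.

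Let $h$ be the radial function with $\nabla h=yf$ that vanishes for $|y|\ge R$. The canonical spin is $\mathsf s=s_\bb-\int hB$. By \eqref{fermi}, \eqref{gyro} and two integrations by parts,
\begin{equation}
\dot{\mathsf s}=\int y\times(\jv\times B)=\om\times\int y\,(\nabla h\cdot B)
=-\om\times\int hB=\om\times\mathsf s .
\label{spin}
\end{equation}
So $|\mathsf s|$ is conserved. For a soliton $-\int hB_\om$ is a constant multiple of $\om$, and $-\om\cdot\int hB_\om=2U_\om\ge0$. Hence the value of $|\mathsf s|$ on solitons is a strictly increasing function of $|\om|$.

\section{The Cauchy problem for $N$ particles}

\subsection{Integration of the Maxwell--Lorentz equations}

Along a motion, $\partial_\tau S_{\zeta(\tau)}$ is linear in $b$. In the inertial coordinates $(s,y)$ of $\zeta(\tau)$ it equals
\[
V=\big(-s\,a\cdot\nabla E_0-a\times B_\om,\ \ -s\,a\cdot\nabla B_\om+a\times E_0+B_{\dot\om}\big).
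\]
Let $W=W_\om[b]$ be the free field with the divergence-free Cauchy data
\begin{equation}
W_E(0)=\nabla\times\big((a\cdot y)B_\om\big),\qquad W_B(0)=-a\times E_0-B_{\dot\om}.
\label{Wdata}
\end{equation}
It is linear in $b$ and affine in $\om$.

\stmt{Lemma 1}\textit{(a) $W=0$ for $|s|>|y|+R$, and $V+W=0$ for $|y|>|s|+R$. At $s=0$ we have $V+W=(4\pi(a\cdot y)\jv,\,0)$.}

\textit{(b) $|\partial^\alpha W|\le C_\alpha|b|\jb{y}^{-1}$ everywhere, and $|\partial^\alpha W|\le C_\alpha|b|\jb{y}^{-2}$ for $|y|>|s|+R$.}

\textit{(c) $\int_\R W\dd s=0$. The field $(E_1,B_1)=\int_0^\infty W\dd s$ is divergence-free and $O(\jb{y}^{-1})$, with $\nabla\times E_1=W_B(0)$ and $\nabla\times B_1=-W_E(0)$.}

\pf The value at $s=0$ follows from $W_E(0)=a\times B_\om+4\pi(a\cdot y)\jv$. The field $V$ is source-free for $|y|>R$, so $V+W$ vanishes in the domain of dependence $|y|>|s|+R$. Each component $\psi$ of $W$ obeys Kirchhoff's formula, which for $s>0$ reads
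\begin{equation}
\psi(s,y)=\frac1{4\pi s}\int_{|y'-y|=s}\big(\partial_s\psi+\partial_n\psi+s^{-1}\psi\big)(0,y')\,\dd S .
\label{kirch}
\end{equation}
For $|y'|>R$ the data $\psi$ and $\partial_s\psi$ are combinations of derivatives of $1/|y'|$ of order at least one. If $s>|y|$, the mean of $1/|y'|$ over the sphere is $1/s$, whatever $y$. So the means of its derivatives vanish. Negative $s$ is analogous, and (a) follows.

The data are $O(\jb{y'}^{-2})$. Their derivatives are $O(\jb{y'}^{-3})$, and so have bounded integrals over all spheres. Thus $\partial^\alpha W=O(\jb{s}^{-1})$. Together with (a) and the formula for $V$ this gives (b).

For (c), integrate Maxwell's equations in $s$. Both integrals are $O(\jb{y}^{-1})$ by (a) and (b). The one over $\R$ is curl-free and divergence-free, so it vanishes. \QED

Let $W_\tau$ denote $W_{\om(\tau)}[b(\tau)]$ placed in the frame of $\zeta(\tau)$, and define $V_\tau$ likewise. Fix an event $x=(t,\xv)$ and let $r=|\xv-q(t)|$. By (a), $W_\tau(x)$ vanishes unless
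\begin{equation}
|t-t(\tau)|\le|\xv-q(\tau)|+C .
\label{supp}
\end{equation}
These $\tau$ form an interval of length at most $C\jb r$. Where $W_\tau(x)\ne0$ we have $\jb y\ge c\jb r$. The set of $\tau$ with $||s|-|y||\le R$ has bounded measure, because the speed is at most $\theta$. Hence, taking the supremum over the interval \eqref{supp},
\begin{equation}
\int|\partial^\alpha W_\tau(x)|\,\dd\tau\le C_\alpha\jb{r}^{-1}\sup|b| .
\label{Wint}
\end{equation}

The $\tau$ for which $x$ is in the causal future of $\cB_\tau$ form a half-line $(-\infty,\tau_-]$. Those for which $x$ is in its causal past form a half-line $[\tau_+,\infty)$. If $x\in\cB_\tau$, then $\tau_-=\tau_+=\tau$. Off the tube $\tau_-<\tau_+$, since the discs are spacelike.

\stmt{Lemma 2}\textit{The expressions
\begin{equation}
F^\ret(x)=S_{\zeta(\tau)}(x)+\int_{-\infty}^\tau W_{\tau'}(x)\,\dd\tau',\qquad
F^\adv=F^\ret-\int_\R W_{\tau'}\,\dd\tau'
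\label{rep}
\end{equation}
do not depend on the choice of $\tau\in[\tau_-(x),\tau_+(x)]$. Both solve Maxwell's equations with Nodvik's current.}

\pf The $\tau$-derivative is $(V_\tau+W_\tau)(x)$, which vanishes on $(\tau_-,\tau_+)$ by Lemma 1(a). Off the tube we may take $\tau$ locally constant, and all terms are source-free. Near the tube we take for $\tau$ the Fermi time of $x$. On $\cB_\tau$, in the coordinates $(s,y)$, we have $\dd\tau=\dd s/\nu$. So the dependence of $\tau$ on $x$ affects only the $s$-derivative, to which it adds $(V+W)/\nu$. Thus $\nabla\cdot E=4\pi f$, the homogeneous equations hold, and
\[
\partial_sE-\nabla\times B=-4\pi\jv+4\pi(a\cdot y)\jv/\nu=-4\pi\jv/\nu .
\]
The integral over $\R$ is a free field. \QED

These are the retarded and advanced fields. Time reversal exchanges them.

\subsection{Cauchy data and the foliation}

Choose a radial cutoff $\chi$ with values in $[0,1]$, equal to $1$ for $|y|\le R(1-\theta^2)^{-1/2}$, and with $|y||\nabla\chi|\le1-\theta$. If the particles are far apart, then
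\[
\Sigma_t=\Big\{\Big(t+\sum_i\chi(\xv-q_i(t))\,v_i(t)\cdot(\xv-q_i(t)),\ \xv\Big):\xv\in\R^3\Big\}
\]
is a spacelike Cauchy surface containing the discs of all $N$ particles. When the accelerations are small, as they will be, the $\Sigma_t$ form a foliation.

Cauchy data consist of states $\zeta_i(0)$ with centers on $t=0$, and of a smooth field on $\Sigma_0$ that satisfies the constraints. Equivalently, they consist of the $\zeta_i(0)$ and the free field $F^0$ for which $F=F^0+\sum S_{\zeta_i(0)}$ on $\Sigma_0$. Continue each motion uniformly into the past, so that $b_i=0$ for $\tau<0$. By Lemma 2 and uniqueness for Maxwell's equations, to the future of $\Sigma_0$ we have
\begin{equation}
F=F^0+\sum_jF_j^\ret .
\label{total}
\end{equation}
We shall also use \eqref{total} with non-uniform pasts.

\subsection{The equations of motion as Volterra equations}

On $\cB_\tau$ write $(E,B)=(E_0,B_\om)+\sH$ with $\sH=(\sE,\sB)$. Let $\sG$ denote the Fermi components on $\cB_\tau$ of the external field $F-F^\ret$, and likewise for other sans-serif letters. By \eqref{rep} and \eqref{supp}, for a fixed large $L$,
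\begin{equation}
\sH=\sG+\int_{\tau-L}^\tau\mathsf W_{\tau'}\,\dd\tau' .
\label{memory}
\end{equation}
The part $(E_0,B_\om)$ contributes nothing to the torque or to $P$. It contributes $\int(a\cdot y)fE_0=Ua/3$ to the force. We compute $\dot P$ from \eqref{fermi}. Then \eqref{line} and \eqref{gyro} become
\begin{align*}
\mathcal M(\om)a&=\int\big[\nu f\sE+\jv\times\sB+y\,\jv\cdot\nabla\times(\nu\sB)+y\,f(\dot\om\times y)\cdot\sE\big],\\
Ds_\bb(\om)\dot\om&=\int y\times(\nu f\sE+\jv\times\sB),
\end{align*}
where $\mathcal M(\om)a=(M_\bb-U/3)a-\int y\,\jv\cdot\nabla\times((a\cdot y)B_\om)$. We abbreviate this system as
\begin{equation}
\cI(\om)\,b=\ell_\om(\sH)+\ell'_\om(\sH)\,b,\qquad \cI=\mathrm{diag}(\mathcal M,Ds_\bb).
\label{red}
\end{equation}
After an integration by parts, $\ell_\om$ and $\ell'_\om$ are linear in finitely many \emph{moments} of $\sH$. By a moment we mean an integral against a fixed smooth function supported in $|y|\le R$. Let $|\sH|_*$ be the largest modulus of these moments and of the components of $\int h\sB$. For a constant field, the first three components of $\ell_\om$ equal $e\sE$.

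Define the $6\times6$ matrices
\[
K_\om(s)\,b=\ell_\om\big(W_\om[b](s,\cdot)\big),\qquad
\cZ_\om(\lambda)=\cI(\om)-\int_0^\infty \mathrm e^{-\lambda s}K_\om(s)\,\dd s .
\]
By Lemma 1(a), $K_\om(s)=0$ for $s\ge2R$. We call $w\in[0,1/R)$ \emph{stable} if, for $|\om|=w$,
\begin{equation}
\det\cI(\om)\ne0,\qquad \det\cZ_\om(\lambda)\ne0\quad\text{for }\mathrm{Re}\,\lambda\ge0 .
\label{stable}
\end{equation}
This says that the linearized one-particle equation is regular and has no undamped mode. It is an open condition on $w$. \emph{From now on each particle is given a stable value $w_i$.} The next statement shows that this allows both fast spin and strong coupling.

\stmt{Proposition 1}\textit{(a) Any given $w<1/R$ is stable after $f$ is multiplied by a sufficiently small constant.}

\textit{(b) Given $f$, there is a set $\mathcal X\subset(0,\infty)$, accumulating at most at $0$, such that all small $w$ are stable whenever $m_\bb-U/3$ and $I_\bb$ are positive and not in $\mathcal X$.}

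\pf (a) If $f$ is multiplied by $\alpha$, then $\cZ_\om=\mathrm{diag}(M_\bb,Ds_\bb)+O(\alpha^2)$ uniformly for $\mathrm{Re}\,\lambda\ge0$.

(b) It suffices to treat $\om=0$. Put $J_b=(a+\dot\om\times y)f$. Then $b'\cdot\ell_0(\sH)=\int J_{b'}\cdot\sE$. By \eqref{Wdata}, the unitary Fourier transform of $W_E$ is the transverse part of $-4\pi|k|^{-1}\sin(|k|s)\hat J_b$. So $\cZ_0(\lambda)$ is diagonal, with entries
\[
m_\bb-\frac U3+\frac{8\pi}3\int\frac{|\hat f|^2\,\dd^3k}{k^2+\lambda^2},\qquad
I_\bb+\frac{8\pi}3\int\frac{|\nabla\hat f|^2\,\dd^3k}{k^2+\lambda^2}.
\]
They are positive for $\lambda\ge0$ and non-real elsewhere in $\mathrm{Re}\,\lambda>0$. For imaginary $\lambda\ne0$ they are real only if $\hat f$, respectively $\nabla\hat f$, vanishes at $|k|=|\lambda|$. These values of $\lambda$ are discrete, and the integrals tend to $0$ as $|\lambda|\to\infty$. \QED

\stmt{Lemma 3}\textit{The first three components of $\cZ_\om(0)\,b$ equal $ma$.}

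\pf We have $\cZ_\om(0)b=\cI b-\ell_\om(E_1,B_1)$. By Lemma 1(c) the terms $\int y\,\jv\cdot\nabla\times(\cdots)$ cancel, which leaves $(M_\bb-U/3)a-\int(fE_1+\jv\times B_1)$. Apply the identity
\[
\int\big[(\nabla\cdot A)A'+(\nabla\cdot A')A\big]=\int\big[A\times(\nabla\times A')+A'\times(\nabla\times A)\big]
\]
to $(E_0,E_1)$ and to $(B_\om,B_1)$. Since $\int E_0\times B_{\dot\om}=0$ by parity, this gives
\begin{align*}
4\pi\int fE_1&=-\int E_0\times(a\times E_0)=-\tfrac23\,a\int E_0^2,\\
4\pi\int\jv\times B_1&=-\int B_\om\times\big(\nabla\times((a\cdot y)B_\om)\big)=-\tfrac12\,a\int B_\om^2 .
\end{align*}
The total is $(M_\bb-U/3+4U/3+U_\om)a=ma$. \QED

\section{A priori estimates}

\subsection{Free fields along world-lines}

A free field of finite energy need not exert an integrable force. Its force is, however, a derivative up to integrable errors.

\stmt{Lemma 4}\textit{(a) Let $F^0$ be a free field with $\|F^0\|<\infty$. There are a smooth function $\Pi(\zeta)\in\R^6$ and a function $\varphi(z)$ such that
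\[
\ell_\om(\sF^0)=u\cdot\partial_z\Pi,\qquad |\sF^0|_*+|\Pi|+|\partial_{\La,\om}\Pi|\le\varphi(z).
\]
Along every world-line, $\sup\varphi+\|\varphi\|_{L^2}\le C\|F^0\|$, and $\varphi\to0$ as $t\to\pm\infty$.}

\textit{(b) For every motion and every interval $I$, $\ \|\int_IW_\tau\dd\tau\|\le C\|b\|_{L^2(I)}$.}

\pf Write $F^0(x)=\int \mathrm e^{ik\cdot x}\tilde F(k)\,\dd^3k/|k|$, integrated over both sheets of the light cone, with $|k|$ the spatial length. Then $\|F^0\|^2=(2\pi)^3\int|\tilde F|^2|k|^{-2}\dd^3k$. Consider
\[
\psi(z;\La,\om)=\int \mathrm e^{ik\cdot z}\,g(k;\La,\om)\,\tilde F(k)\,\dd^3k/|k|,
\]
where $g$ and all its $(\La,\om)$-derivatives are $O(|k|^{-1}\jb{k}^{-2})$. As a function of $z$, $\psi$ solves the wave equation. The norms $\|\partial\psi\|_{L^2(\R^3)}$, $\sup|\psi|$ and $\sup|\partial\psi|$ are at most $C\|F^0\|$. By \eqref{kirch} and the Cauchy--Schwarz inequality, for $t>0$,
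\[
|\psi(t,q(t))|^2\le C\int_{|y-q(t)|=t}\big(|\partial\psi|^2+|y-q(0)|^{-2}|\psi|^2\big)(0,y)\,\dd S .
\]
These spheres sweep out $\R^3$ once, with normal speed at least $1-\theta$. Integrating in $t$ and using Hardy's inequality, we get $\int|\psi(t,q(t))|^2\dd t\le C\|F^0\|^2$; negative $t$ is the same. The $(\La,\om)$-derivatives of $\psi$ obey the same bound. By Sobolev's inequality in these variables, so does $\sup_{\La,\om}|\psi|$. This supremum is Lipschitz in $z$, so it tends to $0$ along the world-line.

Each moment of $\sF^0$ is such a $\psi$, with $g$ bounded and rapidly decreasing. Dividing the multiplier of $\ell_\om(\sF^0)$ by $iu\cdot k$, whose modulus is at least $c|k|$, defines $\Pi$. This proves (a).

By \eqref{Wdata}, the amplitude $\tilde W$ is bounded and rapidly decreasing, together with its derivatives along Lorentz generators. The $L^2$ product of $F^0$ with $W_\tau$ is therefore $b\cdot\psi(\zeta(\tau))$, with $g$ built from $\overline{\tilde W}/|k|$. Now (b) follows by duality. \QED

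\subsection{The response of one particle}

Fix $\om^*$ with $|\om^*|$ stable. We use the Paley--Wiener theorem \cite[Ch.~2]{GLS}: if $k$ is a matrix kernel in $L^1(0,\infty)$ and $\det(1+\hat k(\lambda))\ne0$ for $\mathrm{Re}\,\lambda\ge0$, where $\hat k$ is the Laplace transform, then the resolvent kernel of $k$ is in $L^1$. Since $K_{\om^*}$ is bounded with compact support, \eqref{stable} persists for $\mathrm{Re}\,\lambda\ge-2\kappa$ with some $\kappa>0$. Therefore, for bounded functions on a half-line $(-\infty,\tau_1]$,
\begin{equation}
\cI(\om^*)b-K_{\om^*}*b=g\iff b=\cR g:=\cI(\om^*)^{-1}g+\rho*g,
\label{resolvent}
\end{equation}
where $|\rho(s)|\le C\mathrm e^{-2\kappa s}$ on $s\ge0$ and $\cI(\om^*)^{-1}+\int\rho\,\dd s=\cZ_{\om^*}(0)^{-1}$. Put $\beta(\tau)=\int_{\tau-L}^\tau|b|\,\dd\tau'$.

\stmt{Lemma 5}\textit{Let $b$ be bounded on $(-\infty,\tau_1]$, and let \eqref{red} hold between $\tau_0\ge-\infty$ and $\tau_1$. Suppose that $n=\beta+|\sG|_*$ and $|\om-\om^*|$ are sufficiently small there. Then on that interval $|b|\le Cn$, and
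\begin{gather}
\cI(\om)b-K_\om*b=\ell_\om(\sG)+O(n^2),\label{lin}\\
\beta(\tau)\le C\int_{-\infty}^\tau \mathrm e^{-\kappa(\tau-s)}\Phi(s)\,\dd s,\label{resp}\\
b+\dot\xi=\cZ_\om(0)^{-1}\ell_\om(\sG)+O(n^2),\qquad|\xi|\le C\beta .\label{law}
\end{gather}
Here $\om=\om(\tau)$, while $\Phi=|\sG|_*$ for $s\ge\tau_0$ and $\Phi=|b|$ for $s<\tau_0$.}

\pf By \eqref{memory}, $|\sH|_*\le Cn$, and then $|b|\le Cn$ by \eqref{red}. The integrand in \eqref{memory} is linear in $b(\tau')$. Its coefficients are smooth in $\om(\tau')$ and in the Poincar\'e transformation between the frames at $\tau'$ and $\tau$. These differ by $O(\beta)$ from $\om(\tau)$ and from the time translation by $\tau-\tau'$. This proves \eqref{lin}.

Define $g$ by \eqref{resolvent}. For $\tau\ge\tau_0$, \eqref{lin} gives $|g|\le C\Phi+\eta\beta$ with $\eta$ small. For $\tau<\tau_0$ we have $|g|\le C(|b|+\beta)$. Thus
\[
\beta(\tau)\le C\int_{-\infty}^\tau \mathrm e^{-2\kappa(\tau-s)}(\Phi+\eta\beta)\,\dd s .
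\]
Iterating this inequality gives \eqref{resp} when $C\eta\le\kappa$.

Finally let $K^\sharp_\om(s)=\int_s^\infty K_\om\,\dd s'$. Then $\frac{\dd}{\dd\tau}(K^\sharp_\om*b)=K^\sharp_\om(0)b-K_\om*b+O(|b|\beta)$. So \eqref{law} holds with $\xi=\cZ_\om(0)^{-1}K^\sharp_\om*b$. \QED

\subsection{The field of a distant particle}

Let $t'$ be the retarded time, defined by $t-t'=|q_i(t)-q_j(t')|$. Then $r_{ij}/2\le t-t'\le r_{ij}/(1-\theta)$ and $c\le\dd t'/\dd t\le C$. Call $[t'-L,t'+L]$ the \emph{window}. Let $\beta_{ij}(t)$ be the integral of $|b_j|$ over it, and let $\zeta_j'$ be the state of particle $j$ at its end. Then
\begin{equation}
\|\beta_{ij}\|_{L^p}\le C\|b_j\|_{L^p},\qquad p=2,\infty .
\label{window}
\end{equation}

\stmt{Lemma 6}\textit{If $r=r_{ij}(t)$ is large, then on the disc of particle $i$
\begin{equation}
F_j^\ret=S_{\zeta_j'}+\int_{\rm window}W_\tau\,\dd\tau=F_{ij}+O(r^{-3}+\beta_{ij}/r).
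\label{far}
\end{equation}
Here $F_{ij}=O(r^{-2})$ is a constant tensor with $F_{ij}\cdot u_i=e_j\,\cC(z_i-z_j',u_i,u_j')$, where}
\[
\cC(Z,u,u')=\frac{(u\cdot Z)\,u'-(u\cdot u')\,Z}{\big(Z\cdot Z+(Z\cdot u')^2\big)^{3/2}} .
\]

\pf Let $L$, and then $r$, be large. The disc of $\zeta_j'$ is spacelike to every point of the disc of particle $i$, so we may use it in \eqref{rep}. Times before the window are excluded by \eqref{supp}. In the window $|W_\tau|\le C|b_j|/r$. Off its tube, $S_{\zeta'_j}$ is the field of a uniformly moving point charge plus a dipole field of size $O(r^{-3})$. Let $F_{ij}$ be the value of the former at $z_i$. \QED

For a solution of the form \eqref{total} we now put
\[
n_i=\beta_i+\varphi(z_i)+\sum_{j\ne i}\big(r_{ij}^{-2}+\beta_{ij}/r_{ij}\big),
\]
so that $\beta_i+|\sG_i|_*\le Cn_i$. By Lemma 4, $\ell_\om(\sF^0)=\dot\Pi+O(|b|\varphi)$. We absorb $-\cZ_\om(0)^{-1}\Pi$ into $\xi$. Then \eqref{law} becomes
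\begin{equation}
b_i+\dot\xi_i=\sum_{j\ne i}\Big[\cZ_{\om_i}(0)^{-1}\ell_{\om_i}(\sF_{ij})+O\big(r_{ij}^{-3}+\beta_{ij}/r_{ij}\big)\Big]+O(n_i^2),
\label{law2}
\end{equation}
with $|\xi_i|\le C(\beta_i+\varphi)$. By Lemma 3, the translational part of the main term is $e_i/m_i$ times the electric part of $\sF_{ij}$.

\subsection{Slow clusters}

Let $A$ be a set of particles whose charges have one sign, and put $Q_A=\sum r_{ij}^{-2}$, summed over the pairs in $A$. Define
\[
\mathfrak h_A=\sum_{i\in A}\Big(n_i^2+\sum_{j\notin A}r_{ij}^{-2}+\sum_{j\ne i}\frac{n_i+\beta_{ij}}{r_{ij}}\Big).
\]

\stmt{Lemma 7}\textit{Suppose that on $[t_1,t_2]$ all distances are large, Lemma 5 applies, and $|\om_i-\om_i^*|\le\eta$. Suppose that the velocities in $A$ are within $\eta$ of a constant $v_A$, from the earliest relevant window until $t_2$. If $\eta$ is small, there is a function $\cE_A$ with
\[
c\sum_{i\ne j\in A}r_{ij}^{-1/2}\le\cE_A\le C\sum_{i\in A}\big(|v_i-v_A|+|\xi_i|\big)+C\sum_{i\ne j\in A}r_{ij}^{-1/2}
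\]
such that, for every $t_*\in[t_1,t_2]$,}
\begin{equation}
\sup_{[t_1,t_2]}\cE_A+\int_{t_1}^{t_2}Q_A\,\dd t\le C\Big(\cE_A(t_*)+\int_{t_1}^{t_2}\mathfrak h_A\,\dd t\Big).
\label{cluster}
\end{equation}

\pf Let $\Xi$ stretch space by the factor $\gamma_A$ along $v_A$. Put $x_i=\Xi(q_i-v_At)$, $x_{ij}=x_i-x_j$ and $\mu_i=\gamma_A^2m_i(\om_i^*)$. For $i,j\in A$ the vector $z_i-z_j'$ is within $C\eta r_{ij}$ of the line $(0,q_i-q_j)+\R u_A$. Moreover $\cC(Z,u_A,u_A)$ is constant along that line. Hence
\[
\cC(z_i-z_j',u_i,u_j')=\cC\big((0,q_i-q_j),u_A,u_A\big)+O(\eta r_{ij}^{-2}).
\]
A four-acceleration $(\alpha^0,\boldsymbol\alpha)$ produces $\dd v/\dd t=\gamma^{-2}(\boldsymbol\alpha-v\alpha^0)$. At $v=v_A$ this rule maps the main term above to $\gamma_A^{-2}(q_i-q_j)/|x_{ij}|^3$.

Now $\dd v_i/\dd\tau$ is linear in $a_i$, with coefficients smooth in $\La_i$. Add to $v_i$ the same linear expression in the translational part of $\xi_i$, subtract $v_A$, apply $\Xi$, and call the result $p_i$. By \eqref{law2},
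\[
\frac{\dd x_i}{\dd t}=p_i+O(n_i),\qquad
\mu_i\frac{\dd p_i}{\dd t}=\sum_{j\in A,\,j\ne i}e_ie_j\frac{x_{ij}}{|x_{ij}|^3}+O(\mathfrak h_A+\eta Q_A).
\]
With sums over $A$, and $\hat x=x/|x|$, define
\[
\cE_A^2=\sum_i\tfrac12\mu_i|p_i|^2+\sum_{i<j}\frac{e_ie_j}{|x_{ij}|},\qquad
\mathcal Q=\sum_{i<j}\mu_i\mu_j\,\hat x_{ij}\cdot(p_i-p_j).
\]
The Coulomb terms cancel in the derivative of $\cE_A^2$. Using $r_{ij}^{-2}\le C\cE_A/r_{ij}$, we get
\begin{equation}
|\dd\cE_A/\dd t|\le C(\mathfrak h_A+\eta Q_A)\quad\text{a.e.}
\label{energy}
\end{equation}

In $\dd\mathcal Q/\dd t$, differentiating $\hat x_{ij}$ gives a nonnegative term and an error $O((n_i+n_j)/r_{ij})$. The Coulomb forces contribute
\[
\sum_{i<j}\frac{e_ie_j}{|x_{ij}|^2}\,\hat x_{ij}\cdot\Big[(\mu_i+\mu_j)\hat x_{ij}+\sum_{l\ne i,j}\mu_l(\hat x_{il}-\hat x_{jl})\Big].
\]
This is at least $cQ_A$, because $x\mapsto\hat x$ is a monotone map and $x_{ij}=x_{il}-x_{jl}$. So for small $\eta$ we have $\dd\mathcal Q/\dd t\ge cQ_A-C\mathfrak h_A$. Since $|\mathcal Q|\le C\cE_A$, it follows that $\int Q_A\le C(\sup\cE_A+\int\mathfrak h_A)$. Insert the integral of \eqref{energy} and absorb the term with $\eta$. \QED

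\subsection{The global estimate}

We say that a solution \emph{scatters} as $t\to+\infty$ if the following hold:
\begin{itemize}
\item $b_i\to0$, $r_{ij}\to\infty$, and $(\La_i,\om_i)$ converges to a limit $(\La_i^+,\om_i^+)$;
\item the free field $F^+=F-\sum F_j^\adv$ has finite energy, and
\begin{equation}
\Big\|F(t)-\sum_iS_{(z_i(t),\La_i^+,\om_i^+)}(t)-F^+(t)\Big\|\to0 .
\label{resolution}
\end{equation}
\end{itemize}
By \eqref{spin}, $|\om_i^+|$ and the final rest mass are then determined by the conserved quantity $|\mathsf s_i|$.

Fix $\bar v<\theta$. We start at a time $t_0$ with $|v_i(t_0)|\le\bar v$, and with a free field and a past such that
\begin{equation}
\|F^0\|,\quad \big||\om_i(t_0)|-w_i\big|,\quad \|b_i\|_{L^2\cap L^\infty(t<t_0)},\quad
\sup_{t\le t_0}|v_i(t)-v_i(t_0)|\ \ \le\ \eps .
\label{past}
\end{equation}
For Cauchy data the last two quantities vanish. Partition the particles into clusters, each with charges of one sign, and write $i\sim j$ for different members of one cluster. For a solution on $[t_0,T)$, where $T\le\infty$, put
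\begin{align*}
\Delta(t)&=\sum_i\big(n_i+|v_i-v_i(t_0)|+|\om_i-\om_i(t_0)|\big),\qquad Y=\sum_{i<j}\int_{t_0}^Tr_{ij}^{-2}\dd t,\\
\Theta&=\eps+\sum_{i\sim j}\big(|v_i-v_j|+r_{ij}^{-1/2}\big)(t_0)+\sum_{i\not\sim j,\ i\ne j}\int_{t_0}^Tr_{ij}^{-2}\dd t .
\end{align*}

\stmt{Proposition 2}\textit{There are $\eta_0,C_0>0$, depending also on $\bar v$, with the following property. If $r_{ij}\ge D\ge1/\eta_0$ and $\Delta\le\eta_0$ on $[t_0,T)$, and if $\Theta\le\eta_0$, then
\begin{equation}
Y+\sup_{i\sim j,\;t}r_{ij}^{-1/2}\le C_0\Theta,\qquad
\sup\Delta+\sum_i\|b_i\|_{L^2}\le C_0(\Theta+1/D).
\label{apriori}
\end{equation}
If $T<\infty$, the solution continues uniquely beyond $T$. If $T=\infty$, it scatters.}

\pf It suffices to prove \eqref{apriori} on compact subintervals. Let $n=\sum n_i$. From \eqref{resp}, \eqref{window}, Lemma 4 and Young's inequality,
\[
\|n\|_p\le C\Big(\eps+\sum\|r_{ij}^{-2}\|_p+\|n\|_p/D\Big),\qquad p=2,\infty .
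\]
Hence $\|n\|_\infty\le C(\eps+D^{-2})$ and $\|n\|_2+\|\beta_{ij}\|_2\le C(\eps+Y^{1/2}/D)$. By the Cauchy--Schwarz inequality,
\[
\int\mathfrak h_A\,\dd t\le C\Theta+C(\eps+1/D)\,Y .
\]
Apply Lemma 7 to each cluster, with $t_*=t_0$ and with $v_A$ the initial velocity of one member. Then $\cE_A(t_0)\le C\Theta$. Summing over the clusters and absorbing $Y$ gives the first bound in \eqref{apriori}.

It follows that the right side of \eqref{law2} has $L^1$ norm $O(\Theta)$. Split $\xi=(\xi',\xi'')$ into its translational and rotational parts. By \eqref{kin},
\[
\frac{\dd}{\dd\tau}\,\La\big(1+\Gamma(\xi')\big)=\La\,\Gamma(a+\dot\xi')+O(n^2).
\]
So $\La(1+\Gamma(\xi'))$ and $\om+\xi''$ have total variation $O(\Theta)$. Since $\xi=O(n)$, the second bound follows.

Let $T<\infty$. For $t\le T+1$ all windows end before $T$. So the external field near each particle is already known, and it is smooth. Since $|\sH|_*$ is small, \eqref{red} can be solved for $b$:
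\begin{equation}
b=\big(\cI(\om)-\ell'_\om(\sH)\big)^{-1}\ell_\om(\sH).
\label{solved}
\end{equation}
With \eqref{kin} and \eqref{memory}, this is a Volterra system with smooth nonlinearity. Its solution extends continuously to $T$, and Picard iteration continues it uniquely. The same argument starts the solution at $t_0$ when $\eps$ is small and the distances are large. Any competing solution obeys the same smallness conditions shortly after the last time of agreement, so it coincides with ours.

Let $T=\infty$. Since $Y<\infty$ and $r_{ij}$ is Lipschitz, $r_{ij}\to\infty$. Also $\varphi\to0$. By \eqref{resp}, $n$, $b$ and $\xi$ tend to $0$, so $\La_i$ and $\om_i$ converge. By Lemma 4(b), the field
\begin{equation}
F^+=F^0+\sum_j\int_\R W_{j,\tau}\,\dd\tau
\label{Fout}
\end{equation}
has finite energy. Let $\tau_t$ be the proper time of a particle at laboratory time $t$. On that time slice, \eqref{rep} gives
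\[
F^\adv(x)-S_{\zeta(\tau_t)}(x)=-\int_{\tau_t}^\infty W_\tau(x)\,\dd\tau+\int_{\tau_t}^{\tau(x)}(V_\tau+W_\tau)(x)\,\dd\tau ,
\]
where $\tau(x)$ is the point of $[\tau_-,\tau_+]$ nearest to $\tau_t$. The first term tends to $0$ in norm by Lemma 4(b). The second is supported in a ball of fixed radius and tends to $0$ uniformly. Finally, $S_\zeta$ depends continuously on $(\La,\om)$ in $L^2$. This proves \eqref{resolution}. \QED

\section{Many-body scattering}

\subsection{Global existence and convergence to solitons}

\stmt{Theorem 1}\textit{For every $\bar v<1$ and $\delta>0$ there is $\eps>0$ with the following property. Let the Cauchy data satisfy $|v_i|\le\bar v$, $\ ||\om_i|-w_i|\le\eps$ and $\|F^0\|\le\eps$. Let each pair of particles satisfy initially one of the conditions
\begin{align*}
&\text{(a)}\quad e_ie_j>0,\qquad|v_i-v_j|\le\eps,\qquad r_{ij}\ge1/\eps;\\
&\text{(b)}\quad|q_i-q_j+t(v_i-v_j)|\ge1/\eps+\delta t\quad\text{for all }t\ge0 .
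\end{align*}
Then LED has a unique solution for all $t\ge0$. It scatters, and $\int_0^\infty r_{ij}^{-2}\dd t<\infty$. The same holds for any past that satisfies \eqref{past}.}

\pf Condition (b) implies $|v_i-v_j|\ge\delta$. So if $2\eps<\delta$, the relation (a) is transitive and defines clusters. Let $\eta=\min(\eta_0,\delta/2)$ and $D=\eps^{-1/2}$. Continue the solution as long as $\Delta<\eta$ and all $r_{ij}>D$; this is true initially. During this time a pair of type (b) has $r_{ij}\ge1/\eps+\delta t/2$. Hence $\Theta\le C_\delta\eps^{1/2}$. By \eqref{apriori}, $\Delta\le C_\delta\eps^{1/2}$ and all $r_{ij}\ge c_\delta/\eps$. For small $\eps$ neither threshold is approached, and Proposition 2 concludes the proof. \QED

\stmt{Theorem 2}\textit{Let all charges have the same sign. For every $\bar v<1$ there are $D$ and $\eps>0$ with the following property. Let the Cauchy data satisfy $|v_i|\le\bar v$, $\ ||\om_i|-w_i|\le\eps$, $\|F^0\|\le\eps$ and $r_{ij}>D$. Then either the unique solution exists until two particles reach the distance $D$, or it exists for all $t\ge0$ and scatters.}

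\pf Fix $\vartheta\in(0,1/2)$ with $C_0N^2\vartheta\le1/8$. Among the numbers $\delta=\vartheta^l\eta_0$ with $0\le l\le N^2$, there is one for which $(\vartheta\delta,\delta]$ contains none of the initial values $|v_i-v_j|$. The relation $|v_i-v_j|\le\vartheta\delta$ then defines clusters.

Continue the solution as long as $\Delta<\delta/2$ and all $r_{ij}>D$. For particles in different clusters, the component of $q_i-q_j$ along their initial relative velocity grows at a rate of at least $\delta/2$. So $\int r_{ij}^{-2}\dd t\le8/(\delta D)$, and
\[
\Theta\le\eps+N^2\big(\vartheta\delta+D^{-1/2}+8/(\delta D)\big).
\]
Choose $D$ large and $\eps$ small for all of the finitely many values of $\delta$. Then \eqref{apriori} gives $\Delta\le\delta/4$. Thus only the distance condition can fail. \QED

The sign condition cannot be dropped. Three non-spinning particles with charges $4e,-e,4e$, equally spaced on a line, form a static solution with $F^0=0$ at every large spacing.

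\subsection{Logarithmic asymptotics}

\stmt{Proposition 3}\textit{If $F^0$ is localized, the final velocities of the global solutions in Theorems 1 and 2 are pairwise distinct.}

\pf Suppose that the set $A$ of all particles with final velocity $v_A$ has at least two members. The velocities of different clusters stay apart, so the charges in $A$ have one sign. Let $r(t)$ be the least distance within $A$. Then $r\to\infty$, $r$ is Lipschitz and $r=o(t)$. For $i\in A$ and $j\notin A$ we have $r_{ij}\ge ct$.

This time we do not absorb $\Pi$ in \eqref{law}. Then \eqref{law2} and Lemma 7 hold with $\varphi$ replaced by $|\sF^0|_*=O(t^{-5/2})$, provided this quantity is also added to the error in \eqref{law2} and to $\mathfrak h_A$. Since all $b_j\to0$, we have $|\sG_i|_*=o(1/r)$ for $i\in A$. By \eqref{resp}, $n_i=o(1/r)$. Hence all terms of $\mathfrak h_A$ except the $\beta_{ij}/r_{ij}$ are $o(Q_A)$. Moreover, with $Y(t)=\int_t^\infty Q_A<\infty$, we have $\int_t^\infty|b_j|^2=o(Y(t))$ for $j\in A$.

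We estimate $\int_t^\infty\beta_{ij}r_{ij}^{-1}\dd s$ by the Cauchy--Schwarz inequality, recalling that $\beta_{ij}\in L^2$.
\begin{itemize}
\item If $j\notin A$, the integral is $o(t^{-1/2})$.
\item If $j\in A$, the times $s$ whose window lies after $t$ contribute $o(Y(t))$.
\item For the remaining $s$ we have $s-t\le Cr_{ij}(s)$, and hence $r_{ij}(s)\ge c\,(r(t)+s-t)$. They contribute $o(r(t)^{-1/2})$.
\end{itemize}
Apply \eqref{cluster} with $t_1=t$ and $t_*=t_2\to\infty$. Since $\cE_A(t_2)\to0$, we obtain
\[
r(t)^{-1/2}+Y(t)=o\big(r(t)^{-1/2}+Y(t)\big),
\]
which is absurd. \QED

For distinct four-velocities $u_i^\pm$ put $\gamma_{ij}=-u_i^\pm\cdot u_j^\pm$ and
\begin{equation}
\mathsf c_i^\pm=\frac{e_i}{m_i}\sum_{j\ne i}e_j\,\cC(u_i^\pm,u_i^\pm,u_j^\pm)
=\frac{e_i}{m_i}\sum_{j\ne i}e_j\,\frac{\gamma_{ij}u_i^\pm-u_j^\pm}{(\gamma_{ij}^2-1)^{3/2}} .
\label{dollard}
\end{equation}

\stmt{Lemma 8}\textit{Consider a solution of the form \eqref{total} near $\tau=\pm\infty$, with $F^0$ localized and the $b_i$ bounded. Suppose that $b_i\to0$ and $(\La_i,\om_i)\to(\La_i^\pm,\om_i^\pm)$, with stable $|\om_i^\pm|$ and distinct $u_i^\pm$. Then
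\begin{equation}
b_i=b_i^\pm\tau^{-2}+O(|\tau|^{-5/2}),\qquad
z_i=z_i^\pm+u_i^\pm\tau\mp\mathsf c_i^\pm\log|\tau|+O(|\tau|^{-1/2}),
\label{expansion}
\end{equation}
where $b_i^\pm$ depends only on the limits. If at each end a motion is uniform or satisfies \eqref{expansion}, then $\int_\R W_\tau\dd\tau$ is localized.}

\pf The distances are comparable to $|\tau|$, and the retarded times are comparable to $\tau$, with the same sign. By \eqref{far}, $|\sG_i|_*=O(1/|\tau|)$, so $b=O(1/|\tau|)$ by Lemma 5. A second pass gives $b=O(\tau^{-2})$. Hence $\La$ and $\om$ are within $O(1/|\tau|)$ of their limits, and $z_i=u_i^\pm\tau+O(\log|\tau|)$.

By \eqref{far} and \eqref{loc}, the field $\sG_i$ equals $\sG_i^\pm\tau^{-2}+O(|\tau|^{-5/2})$. Here $\sG_i^\pm$ is the constant field produced at the event $\pm u_i^\pm$ by point charges on the lines $\R u_j^\pm$. Now \eqref{lin} and \eqref{resolvent}, with $\om^*=\om_i^\pm$, give the first formula with
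\[
b_i^\pm=\cZ_{\om_i^\pm}(0)^{-1}\ell_{\om_i^\pm}(\sG_i^\pm).
\]
By Lemma 3, $\dot u_i=\pm\mathsf c_i^\pm\tau^{-2}+O(|\tau|^{-5/2})$. Two integrations give the second formula.

For the last claim, finite energy follows from Lemma 4(b). Let $|\xv|\le\theta't$ with $t$ large; negative $t$ is the same. Put $r=|\xv-q(t)|$. By \eqref{supp}, only $\tau$ comparable to $t$ contribute. If $r\ge t^{1/2}$, then \eqref{Wint} gives the bound $O(t^{-5/2})$.

Let $r\le t^{1/2}$. Then only $|\tau-\tau_t|\le C\jb r$ contributes. Replacing $b(\tau)$ by the constant $b^+\tau_t^{-2}$ costs $O(t^{-5/2})$, by \eqref{Wint}. Next replace $\zeta(\tau)$ by the uniform motion through $\zeta(\tau_t)$. This changes $\La$, $\om$ and the rest frame coordinates of $x$ by $O(\jb r^2t^{-2})=O(1/t)$. So it costs $O(\jb r\,t^{-3})=O(t^{-5/2})$. The remaining integral vanishes by Lemma 1(c). First derivatives are treated in the same way. \QED

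\subsection{The scattering operator}

An \emph{asymptotic datum} consists of a localized free field $F^\pm$ and of states $(z_i^\pm,\La_i^\pm,\om_i^\pm)$ with distinct velocities and stable $|\om_i^\pm|$. A solution \emph{has this datum at} $\pm\infty$ if
\[
b_i\to0,\qquad(\La_i,\om_i)\to(\La_i^\pm,\om_i^\pm),\qquad z_i-u_i^\pm\tau\pm\mathsf c_i^\pm\log|\tau|\to z_i^\pm,
\]
and if $F-\sum F_j^\adv=F^+$, respectively $F-\sum F_j^\ret=F^-$. We identify data that differ by shifts of the proper times or by constant rotations of the frames. Thus a datum amounts to $N$ lines, $N$ spins and a radiation field. Let $\cD_\eps$ be the set of data with
\[
|v_i^\pm|\le\eps,\qquad\big||\om_i^\pm|-w_i\big|\le\eps,\qquad\|F^\pm\|\le\eps .
\]
There is no condition on the positions.

\stmt{Theorem 3}\textit{(i) For every asymptotic datum $\mathsf d$ there is exactly one solution near $\tau=-\infty$ that has the datum $\mathsf d$ at $-\infty$.}

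\textit{(ii) In each of the following cases this solution extends uniquely to all times, scatters, and has a datum $\cS\mathsf d$ at $+\infty$.}
\begin{itemize}
\item[\textit{(a)}] \textit{All charges have the same sign, and $\mathsf d\in\cD_\eps$ with $\eps$ small.}
\item[\textit{(b)}] \textit{The charges, velocities and stable spins are arbitrary, and $\mathsf d$ has positions $\varrho z_i^-$. Here the lines $z_i^-+\R u_i^-$ are fixed and pairwise disjoint, $\|F^-\|$ is small in terms of these lines and the spins, and $\varrho$ is sufficiently large.}
\end{itemize}

\textit{(iii) On these data and their Poincar\'e images, $\cS$ is injective and commutes with the proper orthochronous Poincar\'e group. It preserves the rest mass and the spin magnitude of each particle.}

\textit{(iv) (Asymptotic completeness.) Let all charges have the same sign. For small $\eps$,
\[
\cD_{\eps/C}\subset\cS\cD_\eps\subset\cD_{C\eps}.
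\]
Moreover, consider any Cauchy data as in Theorem 1 with all pairs of type (a) and with $F^0$ localized. Their solution exists for all $t\in\R$ and has asymptotic data at both $-\infty$ and $+\infty$.}

\pf (i) Let $Z=\max|z_i^-|$. Let $C_F$ be the constant in \eqref{loc} for $F^-$ on a cone wider than all the velocities. Other constants may now depend on the $u_i^-$ and $\om_i^-$. For continuous functions on $(-\infty,-T]$ use the norm
\[
\|g\|_T=\sup T^{-1/2}|\tau|^{5/2}|g(\tau)| ,
\]
and consider the ball $\max_i\|b_i-b_i^-\tau^{-2}\|_T\le1$.

Each element of the ball determines motions with the prescribed limits. We integrate $\dot\om$ and \eqref{kin} from $-\infty$ to get $\om$ and $\La$, and then put
\[
z=z^-+u^-\tau+\mathsf c^-\log|\tau|+\int_{-\infty}^\tau\big(u-u^--\mathsf c^-/s\big)\,\dd s .
\]
Then $b=O(\tau^{-2})$, the errors in $\La$ and $\om$ are $O(1/|\tau|)$, and $z=u^-\tau+O(Z+\log|\tau|)$. Take $T\ge C(1+Z+C_F^2)$. For exactly straight lines through the origin, the retarded proper time is $\tau$ times a constant greater than $1$. So all windows lie before $-T$, and \eqref{far} with $F^0=F^-$ gives
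\begin{equation}
|\sG-\sG^-\tau^{-2}|_*\le C(Z+\log|\tau|)|\tau|^{-3}+CC_F|\tau|^{-5/2}.
\label{Gerr}
\end{equation}

Let $\hat b$ be the right side of \eqref{solved}. With $\om^*=\om^-$, define for each particle
\[
\mathcal T(b)=\cR\big[\cI(\om^-)\hat b-K_{\om^-}*b\big]=\cR\big[\ell_{\om^-}(\sG)+\mathcal N\big].
\]
By \eqref{resolvent}, fixed points of $\mathcal T$ are exactly solutions of \eqref{solved}. The remainder $\mathcal N(\tau)$ is a smooth function of three arguments: $\om(\tau)-\om^-$, the restriction of $b$ to $[\tau-L,\tau]$, and the moments of $\sG$. It vanishes when the last two do, and its derivative at the origin is zero. So $\mathcal N=O(|\tau|^{-3})$. The operator $\cR$ is bounded in $\|\cdot\|_T$ uniformly in $T$, and $\cR(g_0\tau^{-2})=\cZ_{\om^-}(0)^{-1}g_0\tau^{-2}+O(|\tau|^{-3})$ for constant $g_0$. Therefore
\[
\|\mathcal T(b)-b^-\tau^{-2}\|_T\le C\big((Z+\log T)/T+C_FT^{-1/2}\big)\le1 .
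\]

Now compare two elements of the ball, and put $d=\|\delta b\|_T(T/|\tau|)^{1/2}$. Then
\[
|\delta b|\le d\,\tau^{-2},\qquad|\delta\La|+|\delta\om|\le Cd/|\tau|,\qquad|\delta z|\le Cd .
\]
Since $\delta z$ is bounded, after enlarging $L$ we may use the same proper-time window in \eqref{far} for both motions. The rest frame coordinates of the point of evaluation change by $O(d)$. The soliton term has gradient $O(|\tau|^{-3})$, so it changes by $O(d|\tau|^{-3})$. By Lemma 1(b), so does the integral of $W_\tau$. The components of $F^-$ change by $O(C_Fd|\tau|^{-5/2})$. Finally,
\[
|\delta\mathcal N|\le C|\tau|^{-1}\Big(\sup_{[\tau-L,\tau]}|\delta b|+|\delta\sG|_*\Big)+C\tau^{-2}|\delta\om| .
\]
So $\mathcal T$ has Lipschitz constant $C(1/T+C_FT^{-1/2})<1$, and it has a unique fixed point. By Lemma 8, every solution with datum $\mathsf d$ lies in the ball once $T$ is large enough. This proves uniqueness.

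(ii) Let $t_0$ be the earliest laboratory time at which some particle has $\tau=-T$. Then $|t_0|$ is comparable to $T$. The last two quantities in \eqref{past} are $O(1/T)$. At $t_0$ the velocities and spins are within $O(1/T)$ of their limits, and the centers are within $O(\log T)$ of the lines of the datum.

In case (a), take $T$ so large that Theorem 1 applies at $t_0$, with all pairs of type (a). In case (b), take $T=C\varrho$. The dilated lines are at distance at least $c(\varrho+|t|)$ from each other at time $t$. Therefore, for $t\ge t_0$ and large $\varrho$,
\begin{align*}
|(q_i-q_j)(t_0)+(t-t_0)(v_i-v_j)(t_0)|&\ge c(\varrho+|t|)-C\log\varrho-C(t-t_0)/\varrho\\
&\ge c'\varrho+\delta(t-t_0).
\end{align*}
Here $\delta>0$ depends only on the lines and the spins. So Theorem 1 applies with all pairs of type (b). In both cases Proposition 3, Lemma 8 and \eqref{Fout} provide the datum at $+\infty$.

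(iii) Having a datum is a frame-independent property, so covariance follows from uniqueness. If $\cS\mathsf d=\cS\mathsf d'$, the two solutions agree near $+\infty$ by the time reverse of (i). They then agree everywhere by the time reverse of the uniqueness argument in Proposition 2. So $\mathsf d=\mathsf d'$. At both ends $|\sH|_*\to0$, so \eqref{spin} gives $|\om_i^+|=|\om_i^-|$.

(iv) For $\mathsf d\in\cD_\eps$ there is a single cluster, and $\Theta\le C\eps$ when $T$ is large. By \eqref{apriori} we may take $D=c\eps^{-2}$, and then $\sup\Delta+\sum\|b_i\|_{L^2}\le C\eps$. With \eqref{Fout} and Lemma 4(b) this gives $\cS\mathsf d\in\cD_{C\eps}$. The other inclusion follows by time reversal.

Condition (a) of Theorem 1 is invariant under time reversal. So Theorem 1, Proposition 3 and Lemma 8 apply to the given Cauchy data in both directions, with $F^\pm=F^0+\sum_j\int_0^{\pm\infty}W_{j,\tau}\,\dd\tau$. \QED

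\section{Open problems}

Theorem 2 leaves close encounters as the remaining question for like charges in weak radiation. When two discs in relative motion overlap, parts of each may lie in the causal future of the other. The equations then cease to be of Volterra type, and it is not clear what the Cauchy problem should mean.

Slow charges of opposite sign are not covered. One expects a bound pair to spiral inward, but the static example after Theorem 2 shows that any general statement must allow for exceptional solutions. We also do not know whether Proposition 3 holds for all radiation of finite energy.

Finally, Proposition 1 permits an electrostatic energy of almost three times the bare rest mass. It does not reach the renormalization limit $m_\bb\to0^+$ of \cite{AK1}, in which the charge lies on a sphere and the equatorial speed tends to $1$. Whether any scattering theory survives in that limit is left open here.

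\end{document}
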